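\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]
\newenvironment{proof}{\begin{trivlist}\item[]\textit{Proof.}}{\hfill$\Box$\end{trivlist}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\seeapp}{\begin{proof}See Appendix A.\end{proof}}

\begin{document}
\title{An almost polynomial bound for sparse M\"obius inversion with applications to lattices and inclusion--exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
M\"obius inversion recovers a signed measure from the masses that it gives to the intersections of a family of sets. We study how much the inversion can magnify these masses when the measure has only $s$ atoms. We show that the magnification is at most $s^{O((\log\log\log s)^{8})}$, whatever the number of sets. A bound of this form therefore holds for the M\"obius function of every lattice with $s$ elements, and for the $\ell_1$ norm of every Boolean function with $s$ monomials. It also holds for the $\ell_1$ norm of the best inclusion--exclusion formula of every family of sets with $s$ Venn regions. The general bounds previously available for these three problems were at best quasi-polynomial, and in each of them the exponent is known to be at least $2-o(1)$. We do not reach a constant exponent, which Knop, Lovett, McGuire and Yuan conjectured for Boolean functions.

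\bigskip\noindent\emph{Keywords}: Boolean function; Inclusion--exclusion formula; Lattice; M\"obius function; Sparsity.
\end{abstract}

\section{Introduction}
In many areas of combinatorics and probability, the quantities within easy reach are the measures of intersections of sets, whereas the quantities of interest are the measures of single cells or of unions. M\"obius inversion passes from the former to the latter. For $n$ sets it involves $2^n$ terms, and it can magnify errors by a factor exponential in $n$. Often, however, only $s\ll 2^n$ cells carry any mass, and one may hope for a factor that is polynomial in $s$.

This question has arisen along three lines of research: (i) the largest M\"obius function of a lattice of given size, (ii) the size of the coefficients of a sparse Boolean function and (iii) the construction of small inclusion--exclusion formulas. We refer to Stanley (2012, Chapter~3), Knop et al.\ (2021) and Goaoc et al.\ (2015), respectively. To the best of our knowledge, in every general upper bound published for these problems the exponent of $s$ grows at least like $\log s$ in the worst case.

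We treat the three problems as instances of a single inequality and reduce the exponent to $O((\log\log\log s)^8)$. This falls short of a polynomial bound. The proof has two parts. An elementary recursion replaces the number of complemented sets by roughly its square root, at the price of a fixed power of $s$. About $\log\log s$ such steps are needed, and the main work consists in showing that their prices do not multiply. For this purpose we introduce partitions of unity by squares of polynomials with small coefficients. We attach to each of them a value that cannot exceed $s$, and we prove that expensive steps of the recursion force this value to grow.

Section~\ref{sec:motiv} recalls the three problems and what is known about them, and Section~\ref{sec:back} fixes the notation. The bound is developed in Section~\ref{sec:main} and applied in Section~\ref{sec:app}. Section~\ref{sec:disc} discusses what remains open. Proofs are collected in Appendix~A.

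\section{Motivating problem: the size of M\"obius coefficients}\label{sec:motiv}
The M\"obius function of a poset with $s$ elements can be exponentially large in $s$, and the exact maximum was found by Ziegler (1991). The corresponding problem for lattices is posed in the exercises of Stanley (2012, Chapter~3), where it is attributed to Lov\'asz. Lattices of subspaces give $s^{2-o(1)}$, and Ziegler (1991) obtained a subexponential upper bound.

Every function $f:\{0,1\}^n\to\{0,1\}$ is a multilinear polynomial with integer coefficients. The number $s$ of its monomials is the rank of the matrix with entries $f(x\wedge y)$, and for this reason it is of interest in communication complexity. Knop et al.\ (2021, Claim~6.4 and Conjecture~6.5) proved that the absolute values of the coefficients add up to at most $n^{O(\log^5 s)}$, and conjectured a bound polynomial in $s$. Further relations between sparsity and $\ell_1$ norm, polynomial on the logarithmic scale up to factors of $\log n$, are given by Chattopadhyay et al.\ (2025).

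Simplified inclusion--exclusion formulas for special families of sets have been studied by Naiman and Wynn (1992) and Dohmen (2003), among others. For an arbitrary family of $n$ sets with $s$ nonempty Venn regions, Goaoc et al.\ (2015) constructed a formula with $s^{O(\log^2 n)}$ terms and coefficients $\pm1$. They also exhibited families for which every formula, even with real coefficients, has $\ell_1$ norm at least $s^{2-o(1)}$. Applied to the principal filters of a lattice, their theorem bounds the M\"obius function by $s^{O(\log^2 s)}$.

A related question is whether a sparse distribution can be recovered from noisy samples. There, the quasi-polynomial bound of Wigderson and Yehudayoff (2016) was improved to $s^{O(\log\log s)}$ by Lovett and Zhang (2015), and to a polynomial by De et al.\ (2016). In that setting any bounded statistic of the sample may be used, whereas here only intersections are available.

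\section{Background and notation}\label{sec:back}
\subsection{M\"obius inversion on a set system}
A \emph{system} is a pair $(\Omega,\A)$, where $\Omega$ is a finite nonempty set of \emph{points} and $\A$ is a family of subsets of $\Omega$ that separates points. We identify a set with its indicator function. A \emph{monomial} is a product of members of $\A$, the empty product being the constant $1$. Logarithms are natural unless a base is shown.

For $z\in\Omega$, let $X_z$ be the product of all the members of $\A$ that contain $z$. Since $\A$ separates points, the relation $X_z(y)=1$ is a partial order on $\Omega$. Hence, in a suitable ordering of the points, the matrix $\{X_z(y)\}_{z,y\in\Omega}$ is triangular with unit diagonal. It is the zeta matrix of the partial order, and its invertibility is the M\"obius inversion formula. In particular the monomials span all real functions on $\Omega$, and we can define
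\[
\|f\|=\min\Big\{\sum_G|\alpha_G|:\ f=\sum_G\alpha_G\,G\Big\},
\]
where $G$ ranges over the monomials and the $\alpha_G$ are real. The symbols $\|\cdot\|_1$ and $\|\cdot\|_\infty$ denote the sum and the maximum of the absolute values of a function.

A \emph{measure} is any function $c:\Omega\to\mathbb R$, and we write $c[f]=\sum_y c(y)f(y)$. The product $cf$ is again a measure. For real $k\ge0$ we put
\[
N_k(c)=\max\Big\{\Big|c\Big[G\prod_{A\in\B}(1-A)\Big]\Big|:\ G\mbox{ a monomial},\ \B\subseteq\A,\ |\B|\le k\Big\}.
\]
Thus $N_0(c)$ is the largest absolute mass of an intersection, and $N_k$ allows up to $k$ complemented sets in addition.

\begin{lem}\label{lem:basic}
For functions $f,g$ and a measure $c$ on a system $(\Omega,\A)$:
\begin{itemize}
\item[(i)] $\|fg\|\le\|f\|\,\|g\|$ and $N_k(cf)\le\|f\|\,N_k(c)$;
\item[(ii)] $N_k$ is a norm, $N_k(c)\le\|c\|_1$ and $N_k(c)\le2^kN_0(c)$;
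\item[(iii)] if $|\A|\le n$, then $\|c\|_\infty\le N_n(c)$;
\item[(iv)] $\|f\|=\max\{c[f]:N_0(c)\le1\}$, and the minimum defining $\|f\|$ is attained with linearly independent monomials.
\end{itemize}
\end{lem}
\seeapp

\subsection{The magnification factor}
Let $\M(s)$ be the supremum of $\|c\|_1/N_0(c)$ over all nonzero measures on all systems with at most $s$ points.

\begin{exmp}[Lattices]\label{ex:lattice}
Let $\Omega=\Lat$ be a finite lattice and let $\A$ consist of the principal filters $\{y:y\ge z\}$. Every monomial is again a principal filter. The measure $c(y)=\mu(y,\hat1)$ gives mass $1$ to the filter of $\hat1$ and mass $0$ to all the others, so that $N_0(c)=1$. The lattice of subspaces of $\mathbb F_2^r$ has $2^{r^2/4+O(r)}$ elements and $|\mu(\hat0,\hat1)|=2^{r(r-1)/2}$. Hence $\M(s)\ge s^{2-o(1)}$.
\end{exmp}

\section{An almost polynomial bound}\label{sec:main}
\subsection{Reducing the number of complements}
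We first compare the norms $N_k$ with one another. A factor $1-A$ is kept when it removes many of the remaining points, and it is expanded otherwise. Branching according to frequency is a familiar device; see Ehrenfeucht and Haussler (1989) and Fredman and Khachiyan (1996).

\begin{lem}\label{lem:tree}
Let $c$ vanish outside a set of at most $r$ points, where $r\ge1$. Let $n\ge0$, $q>1$ and $h=\log r/\log q$. Then
\[
N_n(c)\le\sum_{0\le i\le h}\binom{\lfloor n\rfloor}{i}\;N_{q\log r}(c).
\]
\end{lem}
\seeapp

\begin{cor}\label{cor:tree}
On a system with at most $s$ points, where $s\ge2$, it holds that $N_{2^{2^i}\log s}(c)\le s^{4i+2}N_0(c)$ for every integer $i\ge0$.
\end{cor}
\seeapp

Corollary~\ref{cor:tree} is good enough for $(\log s)^2$ complements, for which the exponent is $O(\log\log\log s)$. To descend from $s$ complements to $(\log s)^2$ takes about $\log\log s$ square roots, and for this range we need a different argument.

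\subsection{Frames}
In the rest of this section $s$ is larger than a suitable absolute constant, and all systems have at most $s$ points. We put
\begin{equation}\label{eq:par}
L=\lceil\log_2\log_2\log s\rceil,\quad K=4L,\quad \eps=1/K,\quad p=1-\eps,\quad \kappa=(\log s)^4 .
\end{equation}
In particular we may assume that $K\ge8$.

\begin{defn}
A \emph{frame} is a family $\Phi=(\Phi_y)_{y\in\Omega}$ of real functions on $\Omega$ such that $\sum_y\Phi_y(x)^2\le1$ for every $x\in\Omega$. It has \emph{cost at most $T$} if $\|\Phi_y\|\le e^T$ for every $y$. For a nonzero measure $c$ and $m>0$, its \emph{value} is
\[
V_m(c,\Phi)=\sum_{y\in\Omega}\bigg\{\Big(\frac{|c(y)|}{\|c\|_\infty}\Big)^{1/m}\Phi_y(y)^2\bigg\}^{p}.
\]
\end{defn}

The value is nondecreasing in $m$ and never exceeds $s$. It can be large because many points carry substantial mass, or because the functions $\Phi_y$ recognize their own points. Since $p$ is close to $1$, the second reason counts for much more than the first.

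\begin{defn}
A nonzero measure $c$ is
\begin{itemize}
\item[(i)] \emph{$(m,\tau,T)$-spread} if $V_m(c,\Phi)\ge e^{\eps\tau}$ for some frame $\Phi$ of cost at most $T$;
\item[(ii)] \emph{$(k,b,T)$-visible} if $N_k(cg)\ge e^{-b}\|c\|_\infty$ for some function $g$ with $\|g\|_\infty\le1$ and $\|g\|\le e^T$.
\end{itemize}
\end{defn}

Our aim is to show that every measure is either spread or visible. Frames of constant functions already show that the masses of a measure that is not spread decay quickly.

\begin{lem}\label{lem:const}
Let $\|c\|_\infty=1$ and $m\ge12K$. If $c$ is not $(m,\tau,0)$-spread, then $\sum_y|c(y)|^{1/12}\le e^\tau$.
\end{lem}
\seeapp

A visible measure leaves a substantial trace on a margin with few sets, and both properties can be carried back from that margin.

\begin{lem}\label{lem:margin}
Let $c$ be $(k,b,T)$-visible, with $b\ge0$. Then there is a nonzero measure $c'$, on a system with at most $s$ points and at most $k$ sets, such that
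\begin{itemize}
\item[(i)] if $c'$ is $(m,\tau,T')$-spread and $m\ge K$, then $c$ is $(m,\tau-b,T')$-spread;
\item[(ii)] if $c'$ is $(k',b',T')$-visible, then $c$ is $(k',b+b',T+T')$-visible.
\end{itemize}
\end{lem}
\seeapp

We shall refine a frame by splitting each of its functions with a further frame. The difficulty is that many different functions may lead to the same point, in which case their contributions to the value do not add up. The next lemma modifies a frame, almost without loss, so that no point is shared too heavily. Its proof uses orthogonalization with pivoting (Businger and Golub, 1965). The residuals are controlled through a determinant, in the manner of DeVore et al.\ (2013).

\begin{lem}\label{lem:balance}
Let $w:\Omega\to[0,1]$ and $F\subseteq\Omega$. Let $\Phi$ be a frame of cost at most $T$ such that $W=\sum_{y\in F}\{w(y)\Phi_y(y)^2\}^p\ge1/2$. Then there are a set $S\subseteq\Omega$ with $|S|\le|F|$, a number $t>0$ and functions $(\Psi_z)_{z\in S}$ such that
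\begin{itemize}
\item[(i)] $\sum_{z\in S}\Psi_z^2\le1$ on $\Omega$, and $\|\Psi_z\|\le|F|^{1/2}e^T$ for every $z\in S$;
\item[(ii)] $w(z)\Psi_z(z)^2\ge t$ for every $z\in S$;
\item[(iii)] $w(y)\sum_{z\in S}\Psi_z(y)^2\le2t$ for every $y\in\Omega$;
\item[(iv)] $|S|\,t^p\ge16W/\kappa$.
\end{itemize}
\end{lem}
\seeapp

\subsection{Spread or visible}
We prove the dichotomy for $2^l$ consecutive square roots by induction on $l$. Put $B=1000K^2$ and, for $0\le l\le L$,
\[
m_l=12K+48l,\qquad \tau_l=(K^2B)^lK^2\log\kappa .
\]
Furthermore, put
\[
\Gamma_0=0,\qquad\Gamma_{l+1}=(1+4\eps)\Gamma_l+18K^3B,\qquad H=100K\,\Gamma_L .
\]
Since $K=4L$, we have $(1+4\eps)^L\le e$, and therefore
\begin{equation}\label{eq:sizes}
12K\le m_l\le24K,\qquad \Gamma_l\le\Gamma_L\le13K^4B,\qquad H=O(K^7).
\end{equation}
The essential point is that, when the number of square roots doubles, $m_l$ and $\Gamma_l$ increase only slightly, while $B$ and $H$ do not change.

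\begin{prop}\label{prop:dich}
Let $0\le l\le L$, $k\ge(\log s)^2$ and $\tau\ge\tau_l$. On a system with at most $s$ points and at most $k^{2^{2^l}}$ sets, every nonzero measure is $(m_l,\tau,\Gamma_l\tau)$-spread or $(k,B\tau,H\tau)$-visible.
\end{prop}
\seeapp

The first alternative is impossible when $\eps\tau>\log s$, and this leads to our main result.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for all sufficiently large $s$,
\[
\M(s)\le s^{C(\log\log\log s)^8}.
\]
\end{thm}
\seeapp

\section{Applications}\label{sec:app}
We now return to the problems of Section~\ref{sec:motiv}. All the implied constants below are absolute.

\subsection{Lattices and Boolean functions}
\begin{cor}
Every lattice $\Lat$ with $s$ elements satisfies
\[
|\mu(\hat0,\hat1)|\le\sum_{y\in\Lat}|\mu(y,\hat1)|\le s^{O((\log\log\log s)^8)} .
\]
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main} to the measure of Example~\ref{ex:lattice}.
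\end{proof}

No gradedness, modularity or shellability is assumed here. Similarly, the next bound does not involve the number of variables, and it holds for all bounded functions.

\begin{cor}\label{cor:poly}
If $f(x)=\sum_{D}f_D\prod_{i\in D}x_i$ is a real multilinear polynomial in $n$ variables with $s$ nonzero coefficients, then
\[
\sum_D|f_D|\le s^{O((\log\log\log s)^8)}\max_{x\in\{0,1\}^n}|f(x)| .
\]
\end{cor}
\seeapp

\subsection{Inclusion--exclusion and binary distributions}
\begin{cor}\label{cor:ie}
Let $F_1,\dots,F_n$ be sets whose union consists of $s$ nonempty Venn regions. Then there are real numbers $\alpha_I$, for $\emptyset\ne I\subseteq\{1,\dots,n\}$, at most $s$ of them nonzero, such that $\sum_I|\alpha_I|\le s^{O((\log\log\log s)^8)}$ and
\[
\nu\Big(\bigcup_{i=1}^nF_i\Big)=\sum_I\alpha_I\,\nu\Big(\bigcap_{i\in I}F_i\Big)
\]
for every finite measure $\nu$ for which the sets $F_i$ are measurable.
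\end{cor}
\seeapp

The distribution $\pi$ of a binary vector $(Y_v)_{v\in V}$ is determined by its mean, or M\"obius, parameters $\mu_D=\Pr(Y_v=1\mbox{ for all }v\in D)$, where $D\subseteq V$ (Drton and Richardson, 2008). For sparse tables this parameterization is stable, uniformly in the number of variables.

\begin{cor}\label{cor:stat}
If two distributions $\pi$ and $\pi'$ on $\{0,1\}^V$ differ in at most $s$ cells, then
\[
\|\pi-\pi'\|_1\le s^{O((\log\log\log s)^8)}\max_{D\subseteq V}|\mu_D-\mu'_D| .
\]
\end{cor}
\seeapp

\section{Discussion}\label{sec:disc}
We have shown that $\log\M(s)/\log s$ lies between $2-o(1)$ and a fixed power of $\log\log\log s$. Whether it is bounded remains open, and so do the conjecture of Knop et al.\ (2021) and the question of a polynomial bound for lattices. We have not tried to optimize the power $8$. A more careful choice of parameters would not remove the triple logarithm: the induction has $L$ levels, each of them multiplies $m$ by at least $1/p$, and this is what forces $\eps$ to be of order $1/L$.

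The formulas of Corollary~\ref{cor:ie} have real coefficients. They improve on those of Goaoc et al.\ (2015) in both the number of terms and the $\ell_1$ norm, but they do not answer the question of those authors about coefficients $\pm1$, and we give no algorithm for finding them. For lattices, our argument bounds the Euler characteristic of the order complex, and it would be of interest to have a comparable bound for its Betti numbers.

\appendix
\section{Proofs}

\subsection*{Proof of Lemma~\ref{lem:basic}}
A product of monomials is a monomial, which gives (i). In (ii), $N_k$ is a maximum of absolute values of linear forms, and these forms span the dual space. The first inequality holds because the test functions take values in $\{0,1\}$, and the second follows by expanding $\prod_{A\in\B}(1-A)$. For (iii), the indicator of a point $z$ is $X_z\prod_{A\not\ni z}(1-A)$. Finally, (iv) is linear programming duality together with the existence of a basic optimal solution.

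\subsection*{Proof of Lemma~\ref{lem:tree}}
Fix a monomial $G_0$ and sets $A_1,\dots,A_{n'}\in\A$, with $n'\le n$. We expand $G_0\prod_i(1-A_i)$ one factor at a time. After $j$ steps we have a signed sum of terms
\[
G\prod_{A\in\B}(1-A)\prod_{i>j}(1-A_i).
\]
To such a term we attach the set $R$ of points in the support of $c$ at which $G\prod_{A\in\B}(1-A)=1$. Terms with $R=\emptyset$ have zero mass and are discarded. Each remaining term is treated as follows.
\begin{itemize}
\item If $|A_{j+1}\cap R|\ge|R|/q$, we add $A_{j+1}$ to $\B$. This multiplies $|R|$ by at most $1-1/q$.
\item Otherwise we expand $1-A_{j+1}$ and obtain two terms, with monomials $G$ and $GA_{j+1}$. In the first $R$ is unchanged, and in the second $|R|$ is multiplied by at most $1/q$.
\end{itemize}
Initially $|R|\le r$, and a term that survives all $n'$ steps has $|R|\ge1$. Such a term therefore has $|\B|\le q\log r$, so that its mass is at most $N_{q\log r}(c)$ in absolute value. Moreover, it has taken the second branch at most $h$ times, and it is determined by the set of steps at which it did so. This gives the stated bound on the number of terms.

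\subsection*{Proof of Corollary~\ref{cor:tree}}
Let $\nu\ge4$, and apply Lemma~\ref{lem:tree} with $r=s$, $n=\nu\log s$ and $q=\sqrt\nu$. Then $h=2\log s/\log\nu\le n$, and the sum of binomial coefficients is at most
\[
(en/h)^h=(e\nu\log\nu/2)^h\le\nu^{2h}=s^4 .
\]
Hence $N_{\nu\log s}(c)\le s^4N_{\sqrt\nu\log s}(c)$. We use this inequality $i$ times, and conclude with $N_{2\log s}(c)\le2^{2\log s}N_0(c)\le s^2N_0(c)$.

\subsection*{Proof of Lemma~\ref{lem:const}}
Let $a=p/(m\eps)\le1/12$ and $Z=\sum_y|c(y)|^a$. The constant functions $\Phi_y=(|c(y)|^a/Z)^{1/2}$ form a frame of cost at most $0$, with value
\[
\sum_y|c(y)|^{a\eps}\,|c(y)|^{ap}\,Z^{-p}=Z^{\eps}.
\]
Thus $Z<e^\tau$, and it remains to note that $|c(y)|^{1/12}\le|c(y)|^a$.

\subsection*{Proof of Lemma~\ref{lem:margin}}
We may assume that $\|c\|_\infty=1$. Let $g$ witness the visibility of $c$, and let $G$ and $\B$ attain $N_k(cg)$. Let $\Omega'$ be the set of nonempty cells of the partition of $\Omega$ generated by $\B$. The members of $\B$ make $\Omega'$ into a system with at most $k$ sets. Every function on $\Omega'$ can be regarded as a function on $\Omega$, and this does not increase $\|\cdot\|$. For $R\in\Omega'$ define
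\[
c'(R)=\sum_{y\in R}c(y)g(y)G(y).
\]
The cell lying outside all the members of $\B$ shows that $\|c'\|_\infty\ge e^{-b}$.

(i) Let $a=p/(m\eps)\le1$ and $Z_R=\sum_{y\in R}|c(y)|^a$. Since $|gG|\le1$ and $a\le1$, we have $|c'(R)|^a\le Z_R$. Given a frame $\Phi'$ on $\Omega'$, put $\Phi_y=(|c(y)|^a/Z_R)^{1/2}\,\Phi'_R$ for $y\in R$, with $\Phi_y=0$ if $Z_R=0$. This is a frame on $\Omega$ of no greater cost. The computation in the proof of Lemma~\ref{lem:const}, carried out in each cell, gives
\[
V_m(c,\Phi)=\sum_RZ_R^{\eps}\,|\Phi'_R(R)|^{2p}\ge\|c'\|_\infty^{p/m}\,V_m(c',\Phi')\ge e^{-\eps b}\,V_m(c',\Phi').
\]

(ii) If $g'$ witnesses the visibility of $c'$, then
\[
N_{k'}(cgg')\ge N_{k'}(c'g')\ge e^{-b-b'} ,
\]
because the monomial $G$ can be absorbed into the test function. Furthermore, $\|gg'\|_\infty\le1$ and $\|gg'\|\le e^{T+T'}$.

\subsection*{Proof of Lemma~\ref{lem:balance}}
Let $\lambda=\lceil4\log_2s\rceil$. We say that a number in $[0,1]$ has \emph{class} $j$, for $0\le j<\lambda$, if it lies in $(2^{-j-1},2^{-j}]$, and that it has class $\lambda$ if it is at most $2^{-\lambda}$. Since $p\ge1/2$,
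\begin{equation}\label{eq:last}
s\,2^{-\lambda p}\le1/s .
\end{equation}
Sort the points $y\in F$ by the class of $w(y)\Phi_y(y)^2$. By (\ref{eq:last}), class $\lambda$ contributes at most $W/2$ to $W$, so some other class contributes at least $W/(2\lambda)$. We obtain a set $S_0\subseteq F$, of size $d$, and a number $t_0>0$ such that
\begin{equation}\label{eq:level}
w(z)\Phi_z(z)^2\ge t_0\quad(z\in S_0),\qquad d\,t_0^p\ge W/(4\lambda).
\end{equation}

For $y\in\Omega$ define vectors of $\mathbb R^d$ by
\[
u(y)=\big(\Phi_z(y)X_z(y)\big)_{z\in S_0},\qquad v_y=w(y)^{1/2}u(y).
\]
They have length at most $1$. Because of the factors $X_z$, the square matrix $Q$ with columns $v_y$, $y\in S_0$, is triangular in a suitable ordering. Hence (\ref{eq:level}) gives $(\det Q)^2\ge t_0^d$, and in particular the vectors $v_y$ span $\mathbb R^d$.

Choose $y_1,\dots,y_d\in\Omega$ successively, so that $v_{y_i}$ is as far as possible from the span of $v_{y_1},\dots,v_{y_{i-1}}$. Let $\rho_i$ be the squared distance, and let $e_1,\dots,e_d$ be the Gram--Schmidt orthonormalization of $v_{y_1},\dots,v_{y_d}$. The points $y_i$ are distinct, $1\ge\rho_1\ge\dots\ge\rho_d>0$, and
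\[
\langle e_i,v_{y_i}\rangle^2=\rho_i,\qquad\sum_{i'\ge i}\langle e_{i'},v_y\rangle^2\le\rho_i\quad(y\in\Omega).
\]
Let $I_j$ be the set of indices $i$ for which $\rho_i$ has class $j$, and let $\beta_j=|I_j|/d$. Below, $j$ ranges over the classes with $I_j\ne\emptyset$. Taking for $i$ the first index of $I_j$, we find that
\begin{equation}\label{eq:block}
\sum_{i\in I_j}\langle e_i,v_y\rangle^2\le2^{-j}\qquad(y\in\Omega).
\end{equation}

Write $Q$ in the basis $e_1,\dots,e_d$ and multiply the rows in $I_j$ by $(2^j\beta_j)^{1/2}$. By (\ref{eq:block}), every column of the resulting matrix has squared length at most $\sum_j\beta_j=1$. Hadamard's inequality therefore gives
\[
t_0\le\prod_j(2^{j}\beta_j)^{-\beta_j}.
\]
Put $U=\max_j|I_j|2^{-jp}$, so that $2^{-jp}\le U/(d\beta_j)$. The entropy of $(\beta_j)$ is at most $\log(\lambda+1)$, and thus
\[
t_0^p\le\frac Ud\prod_j\beta_j^{-(1+p)\beta_j}\le\frac Ud\,(\lambda+1)^2 .
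\]
Together with (\ref{eq:level}), this shows that $U\ge W/\{4(\lambda+1)^3\}$. For large $s$ it follows that $U\ge32W/\kappa>1/s$. By (\ref{eq:last}), the maximum defining $U$ is then attained at some $j<\lambda$. For this $j$ we put
\[
S=\{y_i:i\in I_j\},\qquad t=2^{-j-1},\qquad\Psi_{y_i}(y)=\langle e_i,u(y)\rangle .
\]
Statement (i) follows from Bessel's inequality and from the fact that the coordinates of $e_i$ have absolute sum at most $d^{1/2}$. Statement (ii) holds because $\rho_i>t$ for $i\in I_j$, and (iii) is (\ref{eq:block}). Finally, $|S|t^p\ge U/2$, which gives (iv).

\subsection*{Proof of Proposition~\ref{prop:dich}}
We use induction on $l$, for all admissible $k$, $\tau$ and systems simultaneously. Throughout, we normalize $\|c\|_\infty=1$.

\medskip\noindent\emph{The case $l=0$.} There are at most $k^2$ sets. Suppose that $c$ is not $(m_0,\tau,0)$-spread, and let $E=\{y:|c(y)|\ge e^{-24\tau}\}$. By Lemma~\ref{lem:const},
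\[
|E|\le e^{3\tau},\qquad\sum_{y\notin E}|c(y)|\le e^{-22\tau}e^\tau=e^{-21\tau}.
\]
Apply Lemma~\ref{lem:tree} to the restriction $cE$, with $r=|E|$, $n=k^2$ and $q=\sqrt k$. Here $q\log r\le k$, and the sum of binomial coefficients is at most $(n+1)^h\le q^{5h}=r^5$. By Lemma~\ref{lem:basic}(iii),
\[
1\le N_{k^2}(cE)\le e^{15\tau}N_k(cE).
\]
Hence $N_k(c)\ge e^{-15\tau}-e^{-21\tau}\ge e^{-B\tau}$, and $c$ is visible with $g=1$.

\medskip
Now assume the statement for some $l<L$. Consider a system with at most $k^{2^{2^{l+1}}}$ sets, let $\tau\ge\tau_{l+1}$, and put
\[
m=m_l,\quad m'=m+24,\quad m''=m+48=m_{l+1},\quad\sigma_1=\frac{\tau}{K^2B},\quad\sigma_2=\frac\tau K .
\]
Then $\sigma_2\ge\sigma_1\ge\tau_l$, $B\sigma_1=\eps\sigma_2$ and $\sigma_1+\sigma_2\le\tau/2$.

\medskip\noindent\emph{Step 1: a weak dichotomy.} We claim that every nonzero measure on this system is
\begin{equation}\label{eq:weak}
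\begin{array}{l}
(m,p\sigma,\Gamma_l\sigma)\mbox{-spread for some }\sigma\in\{\sigma_1,\sigma_2\},\\[1mm]
\mbox{or }(k,B\tau/2,H\tau/2)\mbox{-visible}.
\end{array}
\end{equation}
Let $k_1=k^{2^{2^l}}$, so that the system has at most $k_1^{2^{2^l}}$ sets. Apply the induction hypothesis with $k_1$ and $\sigma_1$. If the measure is spread, we are done. Otherwise it is $(k_1,B\sigma_1,H\sigma_1)$-visible, and Lemma~\ref{lem:margin} provides a measure $c'$ on a system with at most $k_1$ sets. Apply the induction hypothesis to $c'$, with $k$ and $\sigma_2$. Since $\sigma_2-B\sigma_1=p\sigma_2$, the two parts of Lemma~\ref{lem:margin} give the two alternatives in (\ref{eq:weak}).

\medskip
Suppose from now on, for a contradiction, that $c$ is neither $(m'',\tau,\Gamma_{l+1}\tau)$-spread nor $(k,B\tau,H\tau)$-visible. Put
\[
w=|c|^{1/m'},\qquad F=\{y:|c(y)|\ge e^{-96K\tau}\}.
\]
By Lemma~\ref{lem:const}, $|F|\le e^{\tau+8K\tau}\le e^{9K\tau}$. Let $\Phi$ be any frame of cost at most $T$, where $T\le\Gamma_{l+1}\tau$, such that $V=V_{m'}(c,\Phi)\ge1$. In Steps 2 to 4 we find $\sigma\in\{\sigma_1,\sigma_2\}$ and a frame $\Phi'$ such that
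\begin{equation}\label{eq:round}
\Phi'\mbox{ has cost at most }T+9K\tau+\Gamma_l\sigma,\qquad V_{m'}(c,\Phi')\ge Ve^{\eps(1-2\eps)\sigma}.
\end{equation}

\medskip\noindent\emph{Step 2: balancing.} By (\ref{eq:sizes}),
\[
\frac p{m'}-\frac p{m''}=\frac{24p}{m'm''}\ge\frac1{48K^2}.
\]
The points outside $F$ therefore contribute to $V$ at most $e^{-2\eps\tau}V_{m''}(c,\Phi)$. As $c$ is not spread, this is at most $e^{-\eps\tau}\le1/2$. Hence Lemma~\ref{lem:balance} applies with $W\ge V/2$. It gives $S$, $t$ and $(\Psi_z)_{z\in S}$ with
\begin{equation}\label{eq:St}
|S|\,t^p\ge8V/\kappa .
\end{equation}
In particular $t^p\ge1/(\kappa|F|)\ge e^{-10K\tau}$. Using $p\ge1/2$ and $m'\le24K$, we obtain
\begin{equation}\label{eq:t}
t^{m'}\ge e^{-480K^2\tau}\ge e^{-B\tau/2}.
\end{equation}

\medskip\noindent\emph{Step 3: splitting.} For $z\in S$ let $g_z=\Psi_z^{2m'}$ and $c_z=cg_z$. Recall that $m'$ is an integer. By Lemmas~\ref{lem:balance}(i) and~\ref{lem:basic}(i), $\|g_z\|_\infty\le1$ and
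\[
\log\|g_z\|\le48K(\Gamma_L\tau+5K\tau)\le H\tau/2 .
\]
Moreover $|c_z|=(w\Psi_z^2)^{m'}$, so that $\|c_z\|_\infty\ge t^{m'}$ by Lemma~\ref{lem:balance}(ii). If some $c_z$ were $(k,B\tau/2,H\tau/2)$-visible, with witness $g$, then by (\ref{eq:t}) the function $g_zg$ would show that $c$ is $(k,B\tau,H\tau)$-visible. So every $c_z$ satisfies the first alternative in (\ref{eq:weak}).

Consequently there are $\sigma\in\{\sigma_1,\sigma_2\}$, a set $S'\subseteq S$ with $|S'|\ge|S|/2$, and frames $\Xi^z$ of cost at most $\Gamma_l\sigma$, such that $V_m(c_z,\Xi^z)\ge e^{\eps p\sigma}$ for every $z\in S'$. Put
\[
r_{zy}=\frac{w(y)\Psi_z(y)^2}{2t},\qquad\xi_{zy}=\Xi^z_y(y)^2 .
\]
By Lemma~\ref{lem:balance}(iii),
\begin{equation}\label{eq:r}
\sum_{z\in S'}r_{zy}\le1\qquad(y\in\Omega).
\end{equation}
We have $1\le pm'/m\le2$, where the first inequality is equivalent to $\eps m'\le24$. It follows that
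\[
\Big(\frac{|c_z(y)|}{\|c_z\|_\infty}\Big)^{p/m}\le(2r_{zy})^{pm'/m}\le4r_{zy},
\]
and hence
\begin{equation}\label{eq:split}
\sum_{y\in\Omega}r_{zy}\,\xi_{zy}^{\,p}\ge\tfrac14e^{\eps p\sigma}\qquad(z\in S').
\end{equation}

\medskip\noindent\emph{Step 4: merging.} For every $y\in\Omega$, choose a unit vector $(\alpha_{zy})_{z\in S'}$ parallel to the vector $(\Psi_z(y)\Xi_y^z(y))_{z\in S'}$, or any unit vector if the latter vanishes. Define
\[
\Phi'_y=\sum_{z\in S'}\alpha_{zy}\,\Psi_z\,\Xi^z_y .
\]
By the Cauchy--Schwarz inequality,
\[
\sum_y(\Phi'_y)^2\le\sum_{z\in S'}\Psi_z^2\sum_y(\Xi_y^z)^2\le1,
\]
so $\Phi'$ is a frame. Furthermore, $\|\Phi'_y\|\le|S'|^{1/2}|F|^{1/2}e^{T+\Gamma_l\sigma}\le|F|\,e^{T+\Gamma_l\sigma}$, which gives the cost stated in (\ref{eq:round}). By the choice of the $\alpha_{zy}$,
\[
w(y)\Phi'_y(y)^2=2t\sum_{z\in S'}r_{zy}\,\xi_{zy}.
\]
The function $x\mapsto x^p$ is concave and vanishes at $0$. Hence (\ref{eq:r}) implies that $(\sum_zr_{zy}\xi_{zy})^p\ge\sum_zr_{zy}\xi_{zy}^p$. Summing over $y$, and using (\ref{eq:split}) and (\ref{eq:St}), we find
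\[
V_{m'}(c,\Phi')\ge t^p\sum_{z\in S'}\sum_{y\in\Omega}r_{zy}\,\xi_{zy}^{\,p}\ge\frac{|S|\,t^p}8\,e^{\eps p\sigma}\ge\frac V\kappa\,e^{\eps p\sigma}.
\]
Since $\log\kappa=\eps^2\tau_0\le\eps^2\sigma$, this proves (\ref{eq:round}).

\medskip\noindent\emph{Step 5: iteration.} Start with the frame in which $\Phi_x=1$ for one point $x$ with $|c(x)|=1$, all the other functions being zero. It has value $1$ and cost at most $0$. Apply (\ref{eq:round}) repeatedly, let $\Sigma$ be the sum of the numbers $\sigma$ used so far, and stop as soon as $\Sigma\ge\tau/(1-2\eps)$. Since $\eps\le1/8$, at all times
\[
\Sigma\le\frac\tau{1-2\eps}+\sigma_2\le(1+4\eps)\tau\le2\tau .
\]
There are thus at most $2\tau/\sigma_1=2K^2B$ rounds, and the cost never exceeds
\[
2K^2B\cdot9K\tau+(1+4\eps)\Gamma_l\tau=\Gamma_{l+1}\tau .
\]
Hence every application of (\ref{eq:round}) is legitimate. The last frame $\Phi$ satisfies $V_{m''}(c,\Phi)\ge V_{m'}(c,\Phi)\ge e^{\eps\tau}$. So $c$ is $(m'',\tau,\Gamma_{l+1}\tau)$-spread, which is the required contradiction.

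\subsection*{Proof of Theorem~\ref{thm:main}}
Let $c$ be a nonzero measure on a system with at most $s$ points. Replace $\A$ by $\{X_z:z\in\Omega\}$. This family still separates points, and its monomials are monomials of the original system, so $N_0(c)$ does not increase. We may therefore assume that there are at most $s$ sets.

Take $k=(\log s)^2$ and $\tau=2K\log s$. By (\ref{eq:par}) we have $2^{2^L}\ge\log s$, so that $k^{2^{2^L}}\ge s$. Furthermore, $\tau_L=e^{O(L\log L)}\log\log s=o(\log s)$, so that $\tau\ge\tau_L$ for large $s$. Thus Proposition~\ref{prop:dich} applies with $l=L$. Every frame has value at most $s$, whereas $e^{\eps\tau}=s^2$. Hence $c$ is not spread, and it is $(k,B\tau,H\tau)$-visible. By Lemma~\ref{lem:basic}(i), and by Corollary~\ref{cor:tree} with $i=L$,
\[
\|c\|_1\le s\,\|c\|_\infty\le s\,e^{(B+H)\tau}N_k(c)\le s^{2K(B+H)+4L+3}\,N_0(c).
\]
By (\ref{eq:sizes}) the exponent is $O(K^8)$, and $K=O(\log\log\log s)$.

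\subsection*{Proof of Corollary~\ref{cor:poly}}
Let $\Omega=\{D:f_D\ne0\}$, $A_i=\{D\in\Omega:i\notin D\}$ and $c(D)=f_D$. For $x\in\{0,1\}^n$ we have $f(x)=c[\prod_{i:x_i=0}A_i]$. Hence $N_0(c)=\max_x|f(x)|$, and Theorem~\ref{thm:main} applies.

\subsection*{Proof of Corollary~\ref{cor:ie}}
Let $\Omega$ consist of the $s$ regions and of one additional point $o$. Let $A_i$ be the set of regions contained in $F_i$, and let $f$ be the indicator of $\Omega\setminus\{o\}$. By Lemma~\ref{lem:basic}(iv), $f$ is a combination of linearly independent monomials whose coefficients have absolute sum $\|f\|\le\M(s+1)$. Evaluation at $o$ shows that the constant monomial has coefficient zero. The other monomials vanish at $o$, so at most $s$ of them occur. We obtain an identity between the indicators of the union and of the intersections of the sets $F_i$, and we integrate it with respect to $\nu$.

\subsection*{Proof of Corollary~\ref{cor:stat}}
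We may assume that $\pi\ne\pi'$. Let $\Omega$ be the set of cells in which the two distributions differ, let $A_v=\{y\in\Omega:y_v=1\}$, and let $c=\pi-\pi'$. Then $c[\prod_{v\in D}A_v]=\mu_D-\mu'_D$ for every $D\subseteq V$, and Theorem~\ref{thm:main} applies.

\section*{References}
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Businger, P. and G. H. Golub (1965). Linear least squares solutions by Householder transformations. \emph{Numerische Mathematik} 7, 269--276.
\item Chattopadhyay, A., Y. Dahiya, and S. Lovett (2025). Exact versus approximate representations of Boolean functions in the De Morgan basis. arXiv:2507.13963.
\item De, A., M. Saks, and S. Tang (2016). Noisy population recovery in polynomial time. In \emph{Proceedings of FOCS 2016}.
\item DeVore, R., G. Petrova, and P. Wojtaszczyk (2013). Greedy algorithms for reduced bases in Banach spaces. \emph{Constructive Approximation} 37, 455--466.
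\item Dohmen, K. (2003). \emph{Improved Bonferroni Inequalities via Abstract Tubes}. Lecture Notes in Mathematics 1826. Springer.
\item Drton, M. and T. S. Richardson (2008). Binary models for marginal independence. \emph{Journal of the Royal Statistical Society, Series B} 70, 287--309.
\item Ehrenfeucht, A. and D. Haussler (1989). Learning decision trees from random examples. \emph{Information and Computation} 82, 231--246.
\item Fredman, M. L. and L. Khachiyan (1996). On the complexity of dualization of monotone disjunctive normal forms. \emph{Journal of Algorithms} 21, 618--628.
\item Goaoc, X., J. Matou\v{s}ek, P. Pat\'ak, Z. Safernov\'a, and M. Tancer (2015). Simplifying inclusion--exclusion formulas. \emph{Combinatorics, Probability and Computing} 24, 438--456.
\item Knop, A., S. Lovett, S. McGuire, and W. Yuan (2021). Log-rank and lifting for AND-functions. In \emph{Proceedings of STOC 2021}. Statements are numbered as in arXiv:2010.08994.
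\item Lovett, S. and J. Zhang (2015). Improved noisy population recovery, and reverse Bonami--Beckner inequality for sparse functions. In \emph{Proceedings of STOC 2015}.
\item Naiman, D. Q. and H. P. Wynn (1992). Inclusion--exclusion--Bonferroni identities and inequalities for discrete tube-like problems via Euler characteristics. \emph{Annals of Statistics} 20, 43--76.
\item Stanley, R. P. (2012). \emph{Enumerative Combinatorics}, Volume 1 (2nd ed.). Cambridge University Press.
\item Wigderson, A. and A. Yehudayoff (2016). Population recovery and partial identification. \emph{Machine Learning} 102, 29--56.
\item Ziegler, G. M. (1991). Posets with maximal M\"obius function. \emph{Journal of Combinatorial Theory, Series A} 56, 203--222.
\end{list}

\end{document}
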